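# Self-similar gelation for Smoluchowski's equation with general kernels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Smoluchowski's coagulation equation with an arbitrary continuous kernel that is homogeneous of degree $\lambda\in(1,2)$, positive on the diagonal and sublinear in the larger size. We prove that it has a one-parameter family of positive self-similar solutions which reach a power law $x^{-\tau}$ in finite time. In a logarithmic variable the profiles are fronts of an order-preserving convolution equation. We determine exactly the interval of exponents $\tau$ for which a monotone front exists, and we show that it is unique in the interior of this interval. For $\tau$ close to $1+\lambda$, and under a Lipschitz condition on the kernel, these solutions attract an open set of solutions of finite mass. The latter conserve mass up to a time $T$ and then form a gel of mass comparable to $(t-T)^{(\tau-2)/(1+\lambda-\tau)}$. All the profiles obtained have algebraic tails.

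**Key words.** coagulation equation, gelation, self-similar solutions, travelling fronts, critical exponents, asymptotic stability.

**AMS subject classifications.** 45K05, 35C06, 45G10, 82C26

## 1. Introduction

This paper concerns the way in which solutions of the coagulation equation
$$
\partial_t f(t,x)=\frac12\int_0^x K(x-y,y)f(t,x-y)f(t,y)\,dy-f(t,x)\int_0^\infty K(x,y)f(t,y)\,dy \tag{1.1}
$$
start to lose mass. Here $f(t,x)$ is the density of clusters of size $x>0$. The kernel $K:(0,\infty)^2\to[0,\infty)$ is assumed to be continuous, symmetric and homogeneous of degree $\lambda$, with
$$
K(1,1)>0,\qquad K(x,y)\le K_0\,x^\nu y^\mu\ \text{ for } y\le x,\qquad 0<\mu\le\nu<1,\quad \mu+\nu=\lambda>1. \tag{1.2}
$$
The standard examples are $(xy)^{\lambda/2}$ and $x^\mu y^\nu+x^\nu y^\mu$.

For kernels of degree $\lambda>1$, part of the mass $\int xf\,dx$ escapes to infinite sizes in finite time [16, 10, 12]. This phenomenon is called gelation. According to the scaling theory of [14, 8, 19], just before the gelation time $T$ the solution should be close to a self-similar one,
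$$
F(t,x)=s(t)^{-\tau}\,\Phi\Big(\frac{x}{s(t)}\Big),\qquad s(t)=\big(\kappa(T-t)\big)^{-1/\kappa},\qquad \kappa=1+\lambda-\tau, \tag{1.3}
$$
with $2<\tau<1+\lambda$. As long as no mass is lost, (1.1) can be written as
$$
\partial_t\int_x^\infty yf(t,y)\,dy=J[f](t,x),\qquad J[f](x)=\int_0^x\!\!\int_{x-y}^\infty yK(y,z)f(y)f(z)\,dz\,dy. \tag{1.4}
$$
The function (1.3) solves (1.4) if and only if
$$
x^2\Phi(x)=(\tau-2)\int_x^\infty y\Phi(y)\,dy+J[\Phi](x),\qquad x>0. \tag{1.5}
$$
It has a finite, nonzero limit as $t\to T$, namely $ax^{-\tau}$, if and only if
$$
\lim_{x\to0}x^\tau\Phi(x)=a\in(0,\infty). \tag{1.6}
$$

For $\lambda<1$, self-similar solutions are known to exist for large classes of kernels, both with finite mass [13, 11] and with algebraic tails [21]. See [3] for $\lambda=1$. The gelling case is much less understood. No conservation law fixes $\tau$, and a function satisfying (1.6) has infinite mass near the origin.

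A complete description is available for $K=xy$, where the Laplace transform applies. Menon and Pego [20] obtained one profile for each $\tau\in[5/2,3)$ and characterized the domains of attraction. The profile with $\tau=5/2$ decays exponentially and all the others decay algebraically.

For non-solvable kernels we are aware of two rigorous constructions. Breschi and Fontelos [4] treat small perturbations of $xy$, although the positivity of their profiles is only established formally. Bonacini, Niethammer and Velázquez [2] consider the diagonal kernel $x^{1+\lambda}\delta(x-y)$, for which the profile solves a delay differential equation. They find an exponentially decaying profile when $\lambda$ is large, and profiles with tail $x^{-1-\lambda}$ when $\tau$ is close to $1+\lambda$. They also ask whether solutions of finite mass can have tails of this type. Numerical and asymptotic results can be found in [18, 9]. To our knowledge, the existence of a nonnegative solution of (1.5)–(1.6) has remained open for general kernels, and already for $(xy)^{3/4}$.

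We solve this existence problem for all kernels satisfying (1.2). For $p\ge0$ let
$$
H(p)=\int_0^1\frac{K(\vartheta,1-\vartheta)}{[\vartheta(1-\vartheta)]^{1+\lambda}}\big(\vartheta^{-p}+(1-\vartheta)^{-p}\big)\big(1-\vartheta^{\lambda+p}-(1-\vartheta)^{\lambda+p}\big)\,d\vartheta\in(0,\infty],
$$
and set
$$
A=\frac4{H(0)},\qquad \Lambda(p)=\frac{2H(p)}{H(0)}-1,\qquad \kappa_*=\sup_{p>0}\frac p{\Lambda(p)},\qquad \tau_*=1+\lambda-\kappa_*. \tag{1.7}
$$
We will see that $2<\tau_*<1+\lambda$. Our first main result, Theorem 3.7, states that (1.5)–(1.6) has a solution for which $x^{1+\lambda}\Phi$ is bounded and nondecreasing **if and only if** $\tau_*\le\tau<1+\lambda$. For $\tau>\tau_*$ this solution is determined by $a$, and for $\tau$ close to $1+\lambda$ uniqueness holds without assuming monotonicity.

The proof uses the variable $X=\ln x$, in which self-similar solutions become travelling waves, as in [15]. No comparison principle is available for (1.1) in this generality. However, the integrated equation (1.5) preserves order. Moreover, the deficit of $\Phi$ with respect to the explicit solution $A\kappa x^{-1-\lambda}$ solves a convolution equation of Fisher–KPP type. The threshold $\tau_*$ plays the role of the minimal speed.

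We then show that these profiles describe the gelation of solutions with finite mass. For this we also assume that $K(\cdot,y)$ is locally Lipschitz on $[y,\infty)$, with
$$
|\partial_xK(x,y)|\le K_0\,x^{\nu-1}y^\mu\qquad\text{for a.e. }x>y, \tag{1.8}
$$
as is the case in the examples above. If $\tau$ is close to $1+\lambda$, every weak solution starting near $F(0,\cdot)$ in a weighted $L^1$ norm converges to $\Phi$ in self-similar variables (Theorem 4.5). Its mass is conserved exactly up to time $T$, and the mass lost shortly afterwards is comparable to $(t-T)^\beta$ with $\beta=(\tau-2)/\kappa$ (Theorem 5.2). Thus, for each of these kernels, every sufficiently large number occurs as the critical exponent of the gel mass. This also answers, for our kernels, the question raised in [2] for the diagonal one.

Our profiles are the counterpart of the algebraically decaying members of the Menon–Pego family. We do not construct the exponentially decaying profile that is expected to attract compactly supported data.

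In Section 2 we rewrite (1.5) as a convolution equation. Section 3 deals with existence, nonexistence and uniqueness of profiles, and Section 4 with their stability. The gel mass is estimated in Section 5. Section 6 contains an example and some open problems, and a technical estimate is proved in the Appendix.

## 2. The profile equation in the logarithmic variable

In this section we fix the notation and exhibit the monotone structure of (1.5). Throughout the paper (1.2) holds, $2<\tau<1+\lambda$, and
$$
\varepsilon=\lambda-1,\qquad \theta=1-\nu,\qquad \sigma=\tau-2 .
$$
Thus $\mu=\varepsilon+\theta$ and $\sigma+\kappa=\varepsilon$. The letters $c,C$ denote positive constants which may change from line to line.

**Definition 2.1.** A *profile* with exponent $\tau$ and amplitude $a$ is a measurable solution $\Phi\ge0$ of (1.5)–(1.6) such that $x^{1+\lambda}\Phi(x)$ is bounded. It is *monotone* if $x^{1+\lambda}\Phi(x)$ is nondecreasing.

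Put $G(X)=x^{1+\lambda}\Phi(x)$ with $X=\ln x$. Multiplying (1.5) by $x^\varepsilon$ and using the homogeneity of $K$, we obtain
$$
G=\sigma EG+B(G,G), \tag{2.1}
$$
where
$$
EG(X)=\int_0^\infty e^{-\varepsilon Y}G(X+Y)\,dY,\qquad B(G_1,G_2)(X)=\iint G_1(X+Y)\,G_2(X+Z)\,dm(Y,Z),
$$
and $m$ is the measure
$$
dm=K(e^Y,e^Z)\,e^{-\varepsilon Y-\lambda Z}\,\mathbf 1_{\{Y<0,\ e^Y+e^Z>1\}}\,dY\,dZ .
$$
Condition (1.6) becomes $e^{-\kappa X}G(X)\to a$ as $X\to-\infty$. Equation (2.1) is invariant under translations, and by a translation we can give $a$ any positive value. We denote by $k_1$ and $k_2$ the densities of the marginals of $m$ in $Y$ and in $Z$.

**Lemma 2.2.** *The total mass $j$ of $m$ is finite and positive, and*
$$
k_2(Z)\le C\min\{e^{\theta Z},e^{-\mu Z}\}. \tag{2.2}
$$
*For $p\ge0$ we have*
$$
\iint\big(e^{-pY}+e^{-pZ}\big)\,dm=\frac{H(p)}{2(\varepsilon+p)}, \tag{2.3}
$$
*and both sides are finite if $p<\theta$. In particular, $A=1/(\varepsilon j)$.*

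*Proof.* Write $y=e^Y$ and $z=e^Z$. On the part of the support where $y\le z$ we have $z>1/2$, and the density of $m$ is at most $K_0y^\theta z^{-\mu}$. On the part where $z<y$ we have $\max\{1/2,1-z\}<y<1$. There the density is at most $Cz^{-\nu}$, and $Y$ ranges over an interval of length at most $Cz$. This gives (2.2) and the finiteness statements. Since $K(1,1)>0$, the square $(-\ln2,0)^2$ has positive measure, so $j>0$.

Now substitute $y=t\vartheta$, $z=t(1-\vartheta)$. The domain becomes $1<t<1/\vartheta$, and integration in $t$ shows that the left-hand side of (2.3) equals
$$
\frac1{\varepsilon+p}\int_0^1\frac{K(\vartheta,1-\vartheta)}{[\vartheta(1-\vartheta)]^{1+\lambda}}\big(\vartheta^{-p}+(1-\vartheta)^{-p}\big)\big(\vartheta-\vartheta^{\lambda+p}\big)\,d\vartheta .
$$
Symmetrizing under $\vartheta\mapsto1-\vartheta$ gives (2.3). ∎

We record three consequences. First, the constant solutions of (2.1) are $0$ and
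$$
G_*=\frac{\kappa}{\varepsilon j}=A\kappa .
$$
Second, since translations are continuous in $L^1$, a bounded solution of (2.1) is uniformly continuous, with a modulus that depends only on $K$ and $\|G\|_\infty$. Third, for such a solution the function $I=\sigma EG$ satisfies
$$
G=I+B(G,G),\qquad I'=\varepsilon I-\sigma G=\kappa I-\sigma B(G,G). \tag{2.4}
$$

In terms of the deficit $u=G_*-G$, equation (2.1) reads $u=\mathcal Nu$, where
$$
\mathcal Nu:=G_*-\sigma E(G_*-u)-B(G_*-u,G_*-u)=Lu-B(u,u), \tag{2.5}
$$
$$
Lu(X)=\int_{\mathbb R}\ell(Y)u(X+Y)\,dY,\qquad \ell(Y)=\sigma e^{-\varepsilon Y}\mathbf 1_{\{Y>0\}}+G_*\big(k_1(Y)+k_2(Y)\big).
$$
The first expression in (2.5) shows that $\mathcal N$ maps the set $\{0\le u\le G_*\}$ into itself and preserves order on it. The second shows that $\mathcal Nu\le Lu$ on this set.

We have $Le^{-pX}=\chi(p)e^{-pX}$, where $\chi(p)=\int\ell(Y)e^{-pY}dY\in(0,\infty]$. The function $\chi$ is convex on $\mathbb R$, and strictly convex where it is finite. By (2.3),
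$$
\chi(p)=\frac{\varepsilon+\kappa\Lambda(p)}{\varepsilon+p}\quad\text{for }p\ge0,\qquad \chi(0)=1+\frac\kappa\varepsilon>1. \tag{2.6}
$$

**Lemma 2.3.** *We have $0<\kappa_*<\varepsilon$. Moreover:*

*(i) If $\kappa>\kappa_*$, then $\chi(p)>1$ for all $p\ge0$.*

*(ii) If $\kappa<\kappa_*$, then the equation $\chi=1$ has a smallest real root $\rho$. This root is positive, and there is $\rho'\in(\rho,2\rho)$ with $\chi(\rho')<1$. There is at most one other real root, and it is larger than $\rho'$.*

*Proof.* Since $\vartheta^{-p}+(1-\vartheta)^{-p}\ge2^{p+1}$, we have $\Lambda(p)\ge2^{p+1}-1$. Also, $\Lambda$ is finite near $0$, and it is lower semicontinuous by Fatou's lemma. Hence the supremum in (1.7) is positive and attained. As $Y<0$ on the support of $m$, the left-hand side of (2.3) exceeds $j$. This means that $\Lambda(p)>p/\varepsilon$, so $\kappa_*<\varepsilon$.

Item (i) follows from (2.6). In case (ii), there is $p_0>0$ with $\chi(p_0)<1$. Then $\chi$ is finite and continuous on $[0,p_0]$, and the assertions follow from $\chi(0)>1$ and strict convexity. ∎

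In case (ii), the inequality $2e^{-\rho'(Y+Z)/2}\le e^{-\rho'Y}+e^{-\rho'Z}$ and the finiteness of $\chi(\rho')$ give the implication
$$
0\le u\le Ce^{-\rho'X/2}\quad\Longrightarrow\quad B(u,u)\le C'e^{-\rho'X}. \tag{2.7}
$$

## 3. Existence and uniqueness of self-similar profiles

We now look for fronts of (2.1) connecting $0$ to $G_*$. We follow the scheme of Diekmann [6] and of Diekmann and Kaper [7] for monostable convolution equations. Their results concern a local nonlinearity and do not apply to $B$, so we give complete proofs.

### 3.1. Construction of monotone profiles

We first check that every increasing front has the right behavior at small sizes.

**Lemma 3.1.** *Let $G\ge0$ be a bounded, nondecreasing, nonconstant solution of (2.1). Then $G>0$, $G(+\infty)=G_*$, and $e^{-\kappa X}G(X)$ has a limit $a\in(0,\infty)$ as $X\to-\infty$.*

*Proof.* By dominated convergence, $G(\pm\infty)$ are constant solutions. Hence $G(-\infty)=0$ and $G(+\infty)=G_*$, and therefore $G\ge I>0$. Since $Y<0$ on the support of $m$,
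$$
B(G,G)(X)\le G(X)\gamma(X),\qquad \gamma(X)=\int k_2(Z)G(X+Z)\,dZ,
$$
and $\gamma(X)\to0$ as $X\to-\infty$. By (2.4), $G/I\to1$ and
$$
\kappa-2\sigma\gamma\le I'/I\le\kappa\qquad\text{near }-\infty. \tag{3.1}
$$
It follows that $G\le Ce^{\kappa X/2}$ on $\mathbb R$. Then $\gamma\le Ce^{\kappa X/2}$ by (2.2). So $\gamma$ is integrable at $-\infty$, and (3.1) shows that $\ln I-\kappa X$ has a finite limit. ∎

**Proposition 3.2.** *If $\kappa\le\kappa_*$, there exists a monotone profile.*

*Proof.* Assume first that $\kappa<\kappa_*$, and take $\rho,\rho'$ from Lemma 2.3. Define
$$
\overline u=\min\{G_*,e^{-\rho X}\},\qquad \underline u=\max\{0,\ e^{-\rho X}-De^{-\rho'X}\}.
$$
For $D$ large we have $\underline u\le\overline u$. Moreover, $\mathcal N\overline u\le\min\{G_*,L\overline u\}\le\overline u$.

By (2.7), $B(\overline u,\overline u)\le C'e^{-\rho'X}$ with $C'$ independent of $D$. Hence, if $D(1-\chi(\rho'))\ge C'$,
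$$
\mathcal N\underline u\ge e^{-\rho X}-\big(D\chi(\rho')+C'\big)e^{-\rho'X}\ge e^{-\rho X}-De^{-\rho'X}.
$$
Since also $\mathcal N\underline u\ge0$, we get $\mathcal N\underline u\ge\underline u$.

The iterates $\mathcal N^n\overline u$ are nonincreasing in $X$ and in $n$, and they stay above $\underline u$. Their limit $u$ solves $u=\mathcal Nu$, with $u\not\equiv0$ and $u(+\infty)=0$. Lemma 3.1 applies to $G=G_*-u$.

If $\kappa=\kappa_*$, take $\kappa_n\uparrow\kappa_*$ and translate the corresponding solutions so that $G_n(0)=A\kappa_n/2$. They are uniformly bounded and equicontinuous. A subsequence converges locally uniformly to a nondecreasing solution $G$ of (2.1) with $G(0)=G_*/2$. This solution cannot be constant, and Lemma 3.1 applies again. ∎

### 3.2. Behavior for large sizes

The next lemma is used for both nonexistence and uniqueness.

**Lemma 3.3.** *Let $u:\mathbb R\to[0,G_*]$ be nonincreasing, with $u\not\equiv0$, $u(+\infty)=0$ and $\mathcal Nu\le u$. Then $u>0$, the quotient $-X^{-1}\ln u(X)$ stays bounded as $X\to+\infty$, and each of its limit points $p$ satisfies $p\ge0$ and $\chi(p)\le1$.*

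*Proof.* We have
$$
\mathcal Nu(X)=\sigma Eu(X)+\iint\big[G_*u(X+Y)+G_*u(X+Z)-u(X+Y)u(X+Z)\big]\,dm,
$$
and the bracket is at least $G_*u(X+Y)$. Choose $h>0$ with $m\{Y<-h\}>0$. Then $u(X)\ge c\,u(X-h)$ for all $X$. Therefore $u>0$, and the nondecreasing function $\zeta=-\ln u$ satisfies $|\zeta(X+Y)-\zeta(X)|\le C(1+|Y|)$.

Let $X_n\to+\infty$ be such that $\zeta(X_n)/X_n\to p$, so that $p\ge0$. Fix $R>0$ and $\eta\in(0,1)$. Define $\ell_R$ like $\ell$, but with the first term restricted to $Y\le R$ and with $m$ restricted to $[-R,R]^2$. Choose $X_0$ such that $u(X_0-R)\le\eta G_*$. For $X\ge X_0$ and $|Y|,|Z|\le R$, the bracket is at least $(1-\eta)G_*\big(u(X+Y)+u(X+Z)\big)$. Dividing the inequality $u\ge\mathcal Nu$ by $u(X)$, we obtain
$$
1\ge(1-\eta)\int\ell_R(Y)\,e^{-(\zeta(X+Y)-\zeta(X))}\,dY,\qquad X\ge X_0 .
$$

We average this inequality over $X\in(X_0,X_n)$. For fixed $Y$, the average of $\zeta(X+Y)-\zeta(X)$ is
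$$
\frac1{X_n-X_0}\Big(\int_{X_n}^{X_n+Y}\zeta-\int_{X_0}^{X_0+Y}\zeta\Big),
$$
which tends to $pY$. Jensen's inequality and Fatou's lemma give $1\ge(1-\eta)\int\ell_R(Y)e^{-pY}dY$. We conclude by letting $\eta\to0$ and $R\to\infty$. ∎

**Corollary 3.4.** *If $\kappa>\kappa_*$, there is no profile with $G\le G_*$.*

*Proof.* Suppose there is one. Let $u=G_*-G$ and $\tilde u(X)=\inf_{h\ge0}u(X-h)$. Since $\mathcal N$ preserves order and commutes with translations, $\mathcal N\tilde u\le\tilde u$. The function $\tilde u$ is nonincreasing, $\tilde u(-\infty)=G_*$, and $u_\infty:=\tilde u(+\infty)<G_*$. Passing to the limit, we find
$$
0\ge\mathcal Nu_\infty-u_\infty=j\,u_\infty(G_*-u_\infty),
$$
so $u_\infty=0$. Now Lemma 3.3, applied to $\tilde u$, contradicts Lemma 2.3(i). ∎

### 3.3. Uniqueness

We use the following case of a theorem of Deny [5]. *Let $\ell\ge0$ be integrable on $\mathbb R$ and not zero almost everywhere. Then every continuous solution $z\ge0$ of $z(X)=\int\ell(Y)z(X+Y)\,dY$ is a combination, with nonnegative coefficients, of the functions $e^{-pX}$ with $p\in\mathbb R$ and $\int\ell(Y)e^{-pY}dY=1$.*

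**Proposition 3.5.** *Let $\kappa<\kappa_*$. Every monotone profile satisfies*
$$
|G_*-G(X)-c_1e^{-\rho X}|\le Ce^{-\rho'X},\qquad X\in\mathbb R, \tag{3.2}
$$
*for some $c_1>0$. Any two monotone profiles differ by a translation in $X$.*

*Proof.* Let $u=G_*-G$. By Lemmas 3.1, 3.3 and 2.3(ii),
$$
\liminf_{X\to+\infty}\big(-X^{-1}\ln u(X)\big)\ge\rho>\rho'/2 .
$$
Hence $u\le Ce^{-\rho'X/2}$ on $\mathbb R$. By (2.7) and $\chi(\rho')<1$, the series $v=\sum_{n\ge0}L^nB(u,u)$ defines a continuous function with $0\le v\le Ce^{-\rho'X}$.

Since $Lu=u+B(u,u)$ and $Lv=v-B(u,u)$, the positive function $z=u+v$ solves $Lz=z$. The bound $z\le C(1+e^{-\rho'X})$ excludes the possible second root of $\chi=1$ from Deny's representation. Therefore $z=c_1e^{-\rho X}$ with $c_1>0$, which gives (3.2).

Given two monotone profiles $G_1,G_2$, translate one of them so that the constants $c_1$ agree. Then $d=|G_1-G_2|\le Ce^{-\rho'X}$, and
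$$
d\le\sigma Ed+B(d,G_1)+B(G_2,d)\le Ld .
$$
Iterating, $d\le C\chi(\rho')^ne^{-\rho'X}$ for every $n$. Hence $d=0$. ∎

For small $\kappa$, monotonicity need not be assumed.

**Proposition 3.6.** *There is $\kappa_1\in(0,\kappa_*)$, depending only on $K$, such that every profile with $\kappa\le\kappa_1$ is monotone.*

*Proof.* We may assume $\kappa\le\min\{\varepsilon/2,\mu/8\}$. We first show that every profile satisfies
$$
\|G\|_\infty\le C\kappa, \tag{3.3}
$$
with $C$ depending only on $K$. By (2.4), $e^{-\varepsilon X}I$ is nonincreasing. Thus $G(X+Y)\ge2^{-\varepsilon}I(X)$ for $-\ln2<Y<0$. It follows that $B(G,G)\ge cI^2$, and so $I'\le\kappa I-c\sigma I^2$.

If $I$ exceeded $\kappa/(c\sigma)$ at some point, it would be unbounded to the left of that point. Hence $I\le C\kappa$, and $\int_X^{X+1}G\le C\kappa$ for all $X$. By (2.2),
$$
B(G,G)(X)\le\|G\|_\infty\int k_2(Z)G(X+Z)\,dZ\le C\kappa\|G\|_\infty .
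$$
Since $G=I+B(G,G)$, this gives (3.3) for small $\kappa$.

By Proposition 3.2, it remains to prove that two profiles $G_1,G_2$ with the same amplitude $a$ coincide. Put $B_i=B(G_i,G_i)$, $d=|G_1-G_2|$ and $[d]_p=\sup_Xe^{-pX}|d(X)|$. By (2.2),
$$
B(e^{pX},e^{qX})\le Ce^{(p+q)X}\qquad\text{for }0\le p,q\le\mu/2 .
$$
As $[G_i]_\kappa<\infty$, we have $[B_i]_{2\kappa}<\infty$. Integrating (2.4) from $-\infty$ gives
$$
G_i(X)=ae^{\kappa X}+B_i(X)-\sigma\int_{-\infty}^Xe^{\kappa(X-X')}B_i(X')\,dX'.
$$
Consequently, for $p>\kappa$,
$$
[d]_p\le\Big(1+\frac\sigma{p-\kappa}\Big)\big[B(d,G_1)+B(G_2,d)\big]_p. \tag{3.4}
$$

If $[d]_p<\infty$ for some $p\in[\kappa,\mu/2]$, then (3.4) gives $[d]_{p+\kappa}<\infty$. Starting from $p=\kappa$, we reach some $p\in[\mu/4,\mu/2]$ with $[d]_p<\infty$. For this $p$, (3.3) and (3.4) yield $[d]_p\le C\kappa[d]_p$, with $C$ depending only on $K$. Thus $d=0$ if $\kappa$ is small. ∎

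Collecting the results of this section, we obtain our first main theorem.

**Theorem 3.7.** *Let $K$ satisfy (1.2), and let $A,\Lambda,\tau_*$ be given by (1.7). Then $2<\tau_*<1+\lambda$, and the following statements hold for $2<\tau<1+\lambda$ and $a>0$.*

*(i) If $\tau\ge\tau_*$, there is a monotone profile $\Phi$ with exponent $\tau$ and amplitude $a$. It is continuous and positive, and*
$$
\Phi(x)\sim ax^{-\tau}\ \text{ as }x\to0,\qquad \Phi(x)\sim A\kappa\,x^{-1-\lambda}\ \text{ as }x\to\infty .
$$

*(ii) If $\tau<\tau_*$, no profile satisfies $\Phi\le A\kappa x^{-1-\lambda}$. In particular, there is no monotone profile.*

*(iii) If $\tau>\tau_*$, the monotone profile with amplitude $a$ is unique. It satisfies $A\kappa-x^{1+\lambda}\Phi(x)\sim c\,x^{-\rho}$ as $x\to\infty$, where $c>0$ and $\rho$ is the smallest positive root of $\rho=\kappa\Lambda(\rho)$.*

*(iv) If $\tau$ is sufficiently close to $1+\lambda$, there is no other profile with exponent $\tau$ and amplitude $a$.*

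## 4. Asymptotic stability of the self-similar solutions

In this section we compare solutions of finite mass with the solution $F$ given by (1.3), where $T>0$ and $\Phi$ is a monotone profile with amplitude $a$. From now on we assume (1.8) and
$$
\kappa\le\min\{\kappa_*,\ \varepsilon/2,\ \theta/4\}.
$$
We set
$$
\delta=\frac\theta2,\qquad \|h\|_{(p)}=\int_0^\infty x^\lambda(1+x)^p|h(x)|\,dx .
$$

The mechanism is the following. Up to time $T$, a perturbation located at a large size $x$ is amplified by at most a factor of order $x^{C\kappa}$. When $\kappa$ is small, the weight $(1+x)^\delta$ absorbs this loss.

We write the right-hand side of (1.1) as $Q(f,f)$, where
$$
\int\varphi\,Q(f_1,f_2)\,dx=\int_0^\infty\!\!\int_y^\infty K(x,y)\,\Delta\varphi(x,y)\,f_1(x)f_2(y)\,dx\,dy,
$$
$$
\Delta\varphi(x,y)=\varphi(x+y)-\varphi(x)-\varphi(y).
$$
Thus the first argument of $Q$ refers to the larger cluster.

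A *weak solution* is a nonnegative function $f\in C([0,\infty);L^1(0,\infty))$ such that $\sup_t\int(1+x)f(t,x)\,dx<\infty$ and $f(t)=f_0+\int_0^tQ(f,f)$ in $L^1$. Since $K\le K_0(1+x)^\nu(1+y)^\nu$ with $\nu<1$, a weak solution exists for every nonnegative $f_0\in L^1((1+x)dx)$; see [17, Section 3]. We do not need it to be unique.

### 4.1. Estimates for the self-similar solution

Let
$$
r(t,x)=\frac1{T-t+bx^{-\kappa}},\qquad b=\frac A{2a}.
$$
This function measures the coagulation rate at size $x$. It satisfies $\partial_t\ln r=r$. The quantity $x\partial_x\ln r=\kappa bx^{-\kappa}r$ lies in $[0,\kappa]$ and increases with $t$.

**Lemma 4.1.** *For $0\le t<T$, the function $x\mapsto x^{1+\lambda}F(t,x)$ is nondecreasing, and*
$$
x^{1+\lambda}F(t,x)\le\min\Big\{\frac A{T-t},\,2ax^\kappa\Big\}\le2A\,r(t,x). \tag{4.1}
$$

*Proof.* By monotonicity, $B(G,G)\le jG_*G=(\kappa/\varepsilon)G\le G/2$, so that $G\le2I$. By (2.4), $e^{-\kappa X}I$ is nonincreasing, and its limit at $-\infty$ is $a$. Hence $G\le\min\{A\kappa,2ae^{\kappa X}\}$. It suffices now to note that $x^{1+\lambda}F=s^\kappa G(\ln(x/s))$. ∎

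We call a weight $v>0$ *admissible* if $v(x)/x$ is nondecreasing and $v(x)/x^{\lambda+\delta}$ is nonincreasing. For such a weight and $y\le x$,
$$
0\le\Delta v(x,y)\le v(x+y)-v(x)+v(y)\le C\,\frac yx\,v(x). \tag{4.2}
$$
Omitting the time variable, we put
$$
q_y(x)=K(x,y)F(x)\mathbf 1_{\{x>y\}},\qquad D_y(x)=q_y(x-y)-q_y(x).
$$

**Lemma 4.2.** *There is a constant $C$, depending only on $K$, such that for every admissible $v$, every $y>0$ and every $t\in[0,T)$,*
$$
\int_0^\infty v(x)|D_y(x)|\,dx+\int_0^\infty\frac yx\,v(x)q_y(x)\,dx\le C\,r(t,y)\,v(y).
$$

The proof is given in Appendix A. The lemma allows us to treat $F$ as a solution of (1.1), despite its singularity at the origin. Let $\omega(x)=\min\{x^\lambda,1\}$.

**Corollary 4.3.** *For $t<T$, the map*
$$
h\mapsto Q(F,h)=\int_0^\infty D_y(\cdot)\,h(y)\,dy-h(\cdot)\int_0^\infty q_{(\cdot)}(z)\,dz \tag{4.3}
$$
*is bounded on $L^1(\omega\,dx)$, with norm at most $C/(T-t)$. Moreover, $F(t)=F(0)+\int_0^tQ(F,F)$ in this space.*

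*Proof.* Apply Lemma 4.2 with $v=x^\lambda$ and with $v=x$, and recall that $D_y$ vanishes on $(0,y)$. We obtain $\int\omega|D_y|\le Cr(y)\omega(y)$ and $\int q_y\le Cr(y)$. This proves the first assertion.

By (4.1), $F(t)$ is bounded in $L^1(\omega\,dx)$. For $\varphi\in C_c^\infty(0,\infty)$, equation (1.4) and Fubini's theorem give
$$
\frac d{dt}\int\varphi F\,dx=\int\Big(\frac\varphi x\Big)'J[F]\,dx=\iint yK(y,z)\Big[\frac{\varphi(y+z)}{y+z}-\frac{\varphi(y)}y\Big]F(y)F(z)\,dy\,dz .
$$
The last integral converges absolutely, because $J[F]$ is locally bounded. Adding the contributions of $(y,z)$ and $(z,y)$, we see that it equals $\int\varphi\,Q(F,F)\,dx$. ∎

### 4.2. Convergence to the self-similar profile

Let $f$ be a weak solution and $h=f-F$. By Corollary 4.3,
$$
\partial_th=Q(F,h)+Q(h,f)\quad\text{in }L^1(\omega\,dx),\qquad 0<t<T. \tag{4.4}
$$
We test this equation with a weighted sign of $h$, as in the uniqueness proofs of [1, 22]. The point of the next lemma is that clusters of $f$ larger than $R$ do not enter the growth rate. Thus no a priori information on the tail of $f$ is needed.

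**Lemma 4.4.** *Let $v$ be admissible, with $v\le Cx^\lambda$ and with $v(x)/x$ constant for $x\ge R$. Let $S>0$ and $\varphi=\min\{v,S\}\operatorname{sgn}h$. Then*
$$
\int\varphi\,\big(Q(F,h)+Q(h,f)\big)\,dx\le C_1\int r\,v\,|h|\,dx+C_1\Big(\int_0^Ry^\lambda|h|\,dy\Big)\int v|h|\,dx,
$$
*where $C_1$ depends only on $K$.*

*Proof.* The second term of (4.3) gives a nonpositive contribution. Hence, by Lemma 4.2,
$$
\int\varphi\,Q(F,h)\,dx\le C\int r\,v\,|h|\,dx .
$$

The double integral defining $\int\varphi\,Q(h,f)$ converges absolutely, since $|\varphi|\le C\omega$ and both $\omega x^\nu h$ and $y^\mu f$ are integrable. With $\tilde f=\min\{f,F\}$ we have $f=\tilde f+h_+$, and so
$$
h(x)f(y)=h(x)\tilde f(y)-h_-(x)h_+(y)+h_+(x)h_+(y). \tag{4.5}
$$
If $y<x$ and $h(x)\ne0$, then (4.2) and (1.2) give
$$
\operatorname{sgn}h(x)\,\Delta\varphi(x,y)\le C\,\frac yx\,v(x),\qquad \frac yx\,K(x,y)\le K_0\Big(\frac yx\Big)^\theta y^\lambda. \tag{4.6}
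$$

By (4.6) and (4.1), the first term of (4.5) contributes at most
$$
C\int v(x)|h(x)|\int_0^x\Big(\frac yx\Big)^\theta r(y)\,\frac{dy}y\,dx\le C\int r\,v\,|h|\,dx .
$$
Since $h_-\le F$, the second term contributes at most
$$
C\int h_+(y)\int\frac yx\,v(x)q_y(x)\,dx\,dy\le C\int r\,v\,|h|\,dy,
$$
where we used Lemma 4.2.

In the third term both $h(x)$ and $h(y)$ are positive. Since $\min\{\cdot,S\}$ is subadditive and $\Delta v\ge0$, we have $\Delta\varphi\le\Delta(\min\{v,S\})\le\Delta v$. Moreover, $\Delta v(x,y)=0$ for $R\le y<x$. By (4.2) and (4.6), this term contributes at most $C\big(\int v\,h_+\big)\int_0^Ry^\lambda h_+$. ∎

We can now prove the stability theorem.

**Theorem 4.5.** *Let $K$ satisfy (1.2) and (1.8). There is $\tau_0\in(\tau_*,1+\lambda)$, depending only on $K$, with the following property. Given $\tau\in[\tau_0,1+\lambda)$ and $a,T>0$, there are $\eta_0,C>0$ such that every weak solution $f$ with $\|f_0-F(0)\|_{(\delta)}\le\eta_0$ satisfies*
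$$
\|f(t)-F(t)\|_{(\delta/2)}\le C\,\|f_0-F(0)\|_{(\delta)},\qquad 0\le t\le T, \tag{4.7}
$$
*where $F(T,x)=ax^{-\tau}$. In particular,*
$$
\int_0^\infty\xi^\lambda\,\big|s(t)^\tau f(t,s(t)\xi)-\Phi(\xi)\big|\,d\xi\le C\,(T-t),\qquad 0\le t<T. \tag{4.8}
$$

*Proof.* Put $N=2C_1$. We choose $\tau_0$ so that, in addition to the previous restrictions on $\kappa$, we have $N\kappa\le\min\{\varepsilon,\delta/2\}$. Consider the weight
$$
w(t,x)=x^\lambda(1+x)^\delta\Big(\frac{r(0,x)}{r(t,x)}\Big)^N .
$$
Then $\partial_tw=-Nrw$ and $1\le\lambda-N\kappa\le x\partial_x\ln w\le\lambda+\delta$, so $w(t,\cdot)$ is admissible. Since $1\le r(t,x)/r(0,x)\le1+Tx^\kappa/b$, we have
$$
c_0\,x^\lambda(1+x)^{\delta/2}\le w(t,x)\le x^\lambda(1+x)^\delta,\qquad c_0=(1+T/b)^{-N}. \tag{4.9}
$$

Fix $t_1<T$ and take $R$ so large that $bR^{-\kappa}\le T-t_1$. Then $r(t,x)\le2r(t,R)$ for $t\le t_1$ and all $x$. Define $v(t,x)=w(t,x)$ for $x\le R$ and $v(t,x)=x\,w(t,R)/R$ for $x>R$. This weight satisfies the assumptions of Lemma 4.4, and
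$$
\partial_tv=-N\,r(t,\min\{x,R\})\,v\le-C_1\,r(t,x)\,v,\qquad t\le t_1. \tag{4.10}
$$
The function $W(t)=\int v|h|\,dx$ is bounded on $[0,t_1]$, by (4.1) and because $f$ has bounded mass. Also, $W(0)\le\eta:=\|h(0)\|_{(\delta)}$.

By (4.4), $t\mapsto h(t,x)$ is absolutely continuous on $[0,t_1]$ for almost every $x$, and $\partial_t|h|=\operatorname{sgn}h\,\partial_th$. Lemma 4.4 and (4.9) therefore give
$$
\int\min\{v,S\}|h|(t)\,dx\le\eta+\int_0^t\!\!\int\big(\mathbf 1_{\{v<S\}}\partial_tv+C_1rv\big)|h|\,dx\,dt'+\frac{C_1}{c_0}\int_0^tW^2\,dt' .
$$
We let $S\to\infty$. By dominated convergence and (4.10),
$$
W(t)\le\eta+\frac{C_1}{c_0}\int_0^tW^2\,dt',\qquad t\le t_1 .
$$
If $\eta\le\eta_0:=c_0/(2C_1T)$, it follows that $W\le2\eta$ on $[0,t_1]$.

Letting $R\to\infty$ and using (4.9), we obtain (4.7) for $t<T$, with $C=2/c_0$. As $t\to T$, we have $f(t)\to f(T)$ in $L^1$ and $F(t,x)\to ax^{-\tau}$ pointwise. So (4.7) holds at $t=T$ by Fatou's lemma. Finally, the integral in (4.8) equals $s^{-\kappa}\|h(t)\|_{(0)}$, and $s^{-\kappa}=\kappa(T-t)$. ∎

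**Remark 1.** The data covered by Theorem 4.5 include $f_0=F(0,\cdot)\mathbf 1_{(x_0,\infty)}$ for small $x_0$. This function belongs to $L^1((1+x)dx)$, and $\|f_0-F(0)\|_{(\delta)}=O(x_0^\kappa)$. They also include all nonnegative functions in $L^1((1+x)dx)$ that are close to it in $\|\cdot\|_{(\delta)}$.

## 5. The mass of the gel

We show here that $T$ is the gelation time of the solutions in Theorem 4.5, and we determine how fast they lose mass afterwards. For a weak solution $f$, let
$$
M(t,x)=\int_x^\infty yf(t,y)\,dy,\qquad M_0=M(0,0),\qquad g(t)=M_0-M(t,0).
$$
The quantity $g(t)$ is the mass of the gel. We also use
$$
P(t,S)=M_0-\int\min\{x,S\}f(t,x)\,dx=g(t)+\int(x-S)_+f(t,x)\,dx .
$$
The function $P(\cdot,S)$ is absolutely continuous, and it is nondecreasing because $\min\{\cdot,S\}$ is subadditive. Letting $S\to\infty$, we see that $g$ is nondecreasing. In particular $g\ge0$, and so $M(t,S)\le2P(t,S/2)$.

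**Lemma 5.1.** *Let $0<p\le\varepsilon$ and $S>0$. For almost every $t$ at which $M(t,x)\le nx^{-p}$ holds for all $x\le S$, we have $\partial_tP(t,S)\le Cn^2S^{\varepsilon-2p}$.*

*Proof.* For $\varphi=\min\{x,S\}$ and $y<x$ we have $0\le-\Delta\varphi\le\min\{y,S\}\mathbf 1_{\{x>S/2\}}$. Also, $y^\mu\min\{y,S\}\le y\min\{y,S\}^\mu$. Hence
$$
\partial_tP\le K_0\int_{S/2}^\infty x^\nu f\,dx\int_0^\infty\min\{y,S\}^\mu\,yf\,dy\le CnS^{\nu-1-p}\int_0^Sx^{\mu-1}M(t,x)\,dx .
$$
The conclusion follows because $\mu-p\ge\theta$. ∎

**Theorem 5.2.** *Let $f$ be as in Theorem 4.5. Then $g(t)=0$ for $0\le t\le T$, and there are $c,C>0$ such that*
$$
c\,(t-T)^\beta\le g(t)\le C\,(t-T)^\beta\quad\text{for }T\le t\le T+1,\qquad \beta=\frac{\tau-2}{1+\lambda-\tau}.
$$
*Moreover, as $x\to\infty$,*
$$
M(t,x)\sim\frac{A\,x^{1-\lambda}}{(\lambda-1)(T-t)}\quad\text{for }t<T,\qquad M(T,x)\sim\frac{a\,x^{2-\tau}}{\tau-2}. \tag{5.1}
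$$

*Proof.* By (4.7), $\int_x^\infty y|h(t,y)|\,dy\le Cx^{-\varepsilon}(1+x)^{-\delta/2}$ for $t\le T$. This gives (5.1). Together with (4.1), it also gives
$$
M(t,x)\le Cx^{-\varepsilon}+C\min\Big\{\frac{x^{-\varepsilon}}{T-t},\,x^{-\sigma}\Big\},\qquad t<T. \tag{5.2}
$$

*Conservation of mass.* Fix $t<T$. By (5.2) and Lemma 5.1 with $p=\varepsilon$, we have $P(t,S)\le P(0,S)+C_tS^{-\varepsilon}$. Letting $S\to\infty$, we get $g(t)=0$.

It follows that $P(t,S)\le\min\{M_0,M(t,S)\}$ for $t<T$. By (5.2) and the continuity of $P$ in time, there is $n_0$ such that
$$
P(T,S)\le n_0S^{-\sigma}\qquad\text{for all }S>0 .
$$
In particular, $g(T)=0$.

*Upper bound.* Given $S_0>0$, let $n(t)=\sup_{S\le S_0}S^\sigma P(t,S)$. This function is nondecreasing and bounded, and $M(t,x)\le Cn(t)x^{-\sigma}$ for $x\le S_0$. Lemma 5.1 with $p=\sigma$ gives
$$
n(t)\le n_0+C_2S_0^\kappa\int_T^tn^2\,dt' .
$$
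Given $t>T$, choose $S_0$ so that $2C_2n_0S_0^\kappa(t-T)=1$. Then $n(t)\le2n_0$, and
$$
g(t)\le P(t,S_0)\le2n_0S_0^{-\sigma}=C(t-T)^{\sigma/\kappa}.
$$

*Lower bound.* We use a concave test function, as in the gelation proofs of [10, 12]. For $S>0$ let
$$
\varphi(x)=\int_0^x\min\{1,(S/z)^{\varepsilon/2}\}\,dz,\qquad V(t)=M_0-\int\varphi f\,dx=g(t)+\int(x-\varphi)f\,dx .
$$
We have $\varphi(x)=x$ for $x\le S$, and $x-\varphi(x)\ge cx$ for $x\ge2S$. Hence $0\le V(t)-g(t)\le M(t,S)$, and by (5.1),
$$
V(T)\ge c_2S^{-\sigma}\qquad\text{for all large }S. \tag{5.3}
$$
By concavity, $-\Delta\varphi\ge0$. For $S\le y\le x$ we have the stronger bound
$$
-\Delta\varphi(x,y)=\int_0^y\big(\varphi'(z)-\varphi'(x+z)\big)\,dz\ge\frac y2\big(\varphi'(y)-\varphi'(3y/2)\big)=c\,y\,(S/y)^{\varepsilon/2}.
$$

Choose $q>1$ such that $K$ is positive on $[1,q]^2$, and let $m_i(t)=M(t,Sq^i)-M(t,Sq^{i+1})$ for $i\ge0$. If $x,y\in[Sq^i,Sq^{i+1}]$, then $-K\Delta\varphi\ge c\,xy\,S^\varepsilon q^{i\varepsilon/2}$. We test the equation with $\min\{\varphi,R\}$, which is bounded and concave, and let $R\to\infty$. This shows that $V$ is nondecreasing. By Fatou's lemma and the Cauchy–Schwarz inequality, it also gives
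$$
V(t)-V(T)\ge cS^\varepsilon\int_T^t\sum_{i\ge0}q^{i\varepsilon/2}m_i^2\,dt'\ge c_3S^\varepsilon\int_T^t(V-g)^2\,dt' .
$$

Suppose that $g(t)\le V(T)/2$ for some $t>T$. Then $V-g\ge V/2$ on $[T,t]$. On this interval $V$ therefore dominates the solution of $z'=c_3S^\varepsilon z^2/4$ with $z(T)=V(T)$. Since $V\le M_0$, this solution cannot blow up on $[T,t]$, and (5.3) yields
$$
t-T\le\frac4{c_3S^\varepsilon V(T)}\le\frac{4S^{-\kappa}}{c_2c_3}.
$$
Thus, for $t-T=8S^{-\kappa}/(c_2c_3)$, we must have $g(t)>c_2S^{-\sigma}/2=c\,(t-T)^{\sigma/\kappa}$. This proves the lower bound for small $t-T$. It extends to $[T,T+1]$ because $g$ is nondecreasing. ∎

## 6. An example and open problems

**Example 1.** For $K=(xy)^{\lambda/2}$ with $1<\lambda<2$, the threshold can be written in terms of the Gamma function. Let $\mathrm B$ be Euler's Beta function. For $\gamma>1$ we have
$$
\int_0^1\vartheta^{\alpha-1}(1-\vartheta)^{\alpha'-1}\big(1-\vartheta^\gamma-(1-\vartheta)^\gamma\big)\,d\vartheta=\mathrm B(\alpha,\alpha')-\mathrm B(\alpha+\gamma,\alpha')-\mathrm B(\alpha,\alpha'+\gamma),
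$$
and this identity extends analytically to $\alpha,\alpha'\in(-1,0)$. Take $\alpha=-\lambda/2-p$, $\alpha'=-\lambda/2$ and $\gamma=\lambda+p$. Then $\alpha+\alpha'+\gamma=0$, so the last two terms vanish. We obtain
$$
H(p)=\frac{2\,\Gamma(-\lambda/2)\,\Gamma(-\lambda/2-p)}{\Gamma(-\lambda-p)}\qquad\text{for }0\le p<1-\lambda/2,
$$
while $H(p)=\infty$ for larger $p$. Together with (1.7), this determines $A$ and $\tau_*$.

Several questions remain open. Theorem 3.7(ii) does not exclude profiles with $\tau<\tau_*$ for which $x^{1+\lambda}\Phi$ overshoots $A\kappa$. The analysis of the diagonal kernel in [2] suggests that the family continues in this way and ends at an exponentially decaying profile. Our method does not reach this range, because it is confined to $0\le G\le G_*$.

We have not proved uniqueness at $\tau=\tau_*$, and our stability result requires $\tau$ to be close to $1+\lambda$. In view of the instabilities found in [15] for kernels concentrated near the diagonal, stability on the whole interval $[\tau_*,1+\lambda)$ may depend on the kernel. Finally, it would be interesting to characterize the domains of attraction in terms of the tail of the initial data, as was done in [20] for $K=xy$.
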